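\documentclass{article}

\usepackage{times}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\Alg}{\mathfrak A}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\dom}{\mathop{\mathrm{dom}}\nolimits}
\newcommand{\ad}{\mathop{\mathrm{ad}}\nolimits}
\newcommand{\im}{\mathop{\mathrm{Im}}\nolimits}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\textbf{Asymptotic completeness for quantum spin systems\\ on homogeneous trees}}
\author{Claude}
\date{Autonomous unpublished manuscript}
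\maketitle
\vspace{-1cm}

\begin{abstract}
We study weakly coupled spins $\frac12$ in a magnetic field, on a homogeneous tree of any degree
larger than two. For an open set of couplings, which contains the transverse field Ising model,
scattering in the ground state representation is asymptotically complete at all energies and for
any number of particles. In particular the Hamiltonian is purely absolutely continuous above its
ground state. The XY model and its small XXZ perturbations are also covered. The main tool is a
positive commutator estimate which is uniform in the number of particles.
\end{abstract}

\textbf{Key words and phrases:} spin system, tree, positive commutator, asymptotic completeness.

\textbf{2020 Mathematics Subject Classification:} 81U10, 82B20, 47A40, 05C63.

\section{Introduction}

Let $X$ be the homogeneous tree of degree $q+1$, where $q\ge2$, and let $h$ be its adjacency
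operator in $\ell^2(X)$. Each vertex $x$ carries a spin $\frac12$, with states $|0\rangle$ and
$|1\rangle$, lowering operator $b_x$ and occupation number $n_x:=b_x^*b_x$. We consider the
formal Hamiltonian
\begin{equation}\label{model}
H_\lambda:=\sum_{x\in X}n_x+\lambda\sum_{x\sim y}V_{xy}.
\end{equation}
The second sum runs over the unoriented edges, and $V$ is a selfadjoint operator in
$\mathbb C^2\otimes\mathbb C^2$ which commutes with the exchange of the two factors. The choice
$V=\sigma_1\otimes\sigma_1$ gives the Ising model in a transverse field. For small $\lambda$ the
lowest excitations behave as particles. We ask whether every state of the ground state
representation breaks up into independent particles at large times.

This is the problem of asymptotic completeness. It is solved for $N$-body Schr\"odinger operators
with short-range potentials in Euclidean space \cite{SS}, but little is known for spin systems.
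The Heisenberg chain can be treated by the Bethe Ansatz \cite{BT}, and on $\mathbb Z^d$
completeness holds for two magnons \cite{GS}. For gapped systems on $\mathbb Z^d$, scattering
states with any number of particles are constructed in \cite{Ya,BDN}, where their completeness is
left open. Quantum field theory is in a similar situation. The classical results concern the
energy ranges of two or three particles \cite{SZ,CD}, integrable models \cite{Le}, or
interactions with a spatial cutoff \cite{DG}. We know of no earlier proof of completeness at all
energies for a homogeneous spin system which is not exactly solvable.

Our starting point is the work of M\u antoiu, Richard and Tiedra de Aldecoa \cite{MRT}. They
view the XY chain with $N$ reversed spins as the adjacency operator of a graph, whose vertices
are the $N$-element subsets of $\mathbb Z$. This operator has the form $U+U^*$ with $U$ normal,
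and a commutator method shows that it is absolutely continuous away from the origin. They also
observe that this structure is lost on $\mathbb Z^2$. On a tree $U$ is not normal either, but we
find that $U^*U-UU^*$ is positive for every $N$, and that it dominates the number of adjacent
particles. We then modify the conjugate operator so that the commutator controls pairs of
particles at any distance, with constants independent of $N$. This uniformity is what allows
interactions which create and destroy particles.

We state here the result for \eqref{model}. It involves the two real numbers
$$
\kappa:=\langle10|V|01\rangle,\qquad
\Delta:=\langle11|V|11\rangle-2\langle10|V|10\rangle+\langle00|V|00\rangle,
$$
and the bosonic Fock space $\FF$ over $\ell^2(X)$, with vacuum $\Omega_0$ and creation operators
$c^*(f)$.

\begin{Theorem}\label{first}
There exists $\Delta_0>0$, depending only on $q$, such that the following holds if $\kappa\ne0$,
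$|\Delta|\le\Delta_0|\kappa|$ and $\lambda\ne0$ is small enough.
\begin{enumerate}
\item[(a)] The model \eqref{model} has a unique ground state. Let $\HH_\lambda$ be the Hilbert
space of the associated representation, $\Omega$ the cyclic vector and $\mathsf H\ge0$ the
generator of the dynamics, with $\mathsf H\Omega=0$.
\item[(b)] There exist exponentially localised observables $\tilde b_x$ and a bounded selfadjoint
function $h_\lambda$ of $h$ such that, with $\tilde b^*(f):=\sum_xf(x)\tilde b_x^*$,
$$
\|\tilde b^*(f)\Omega\|=\|f\|,\qquad\mathsf H\,\tilde b^*(f)\Omega=\tilde b^*(h_\lambda f)\Omega,
\qquad f\in\ell^2(X).
$$
\item[(c)] For all $N$ and all $f_1,\dots,f_N\in\ell^2(X)$ the limits
$$
W_\pm\,c^*(f_1)\cdots c^*(f_N)\Omega_0:=\lim_{t\to\pm\infty}\e^{it\mathsf H}\,
\tilde b^*(\e^{-ith_\lambda}f_1)\cdots\tilde b^*(\e^{-ith_\lambda}f_N)\Omega
$$
exist, and they define unitary operators $W_\pm$ from $\FF$ onto $\HH_\lambda$.
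\end{enumerate}
Moreover $\mathsf H=W_\pm\,\dd\Gamma(h_\lambda)W_\pm^*$, and $\mathsf H$ is purely absolutely
continuous on $\Omega^\perp$.
\end{Theorem}

Section \ref{method} recalls the commutator method. The general results are stated in Section
\ref{statement} and proved in Section \ref{proofs}. Theorem \ref{first} is deduced from them in
Section \ref{weak}, and examples follow in Section \ref{examples}. In the last section we come
back to the XY model, for which no weak coupling is needed, and we indicate the limits of the
method. In particular we prove nothing about $\mathbb Z^d$, nor about the isotropic Heisenberg
model.

\section{The method of positive commutators}\label{method}
\setcounter{equation}{0}

Scalar products are antilinear in the first argument. We write $\av T_\psi:=\av{\psi,T\psi}$, or
simply $\av T$. If $H$ is selfadjoint and $K$ is symmetric with $\dom H\subset\dom K$, we put
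$$
\av{i[H,K]}_\psi:=i\av{H\psi,K\psi}-i\av{K\psi,H\psi},\qquad\psi\in\dom H.
$$

\begin{Lemma}\label{smooth}
Assume that this form is nonnegative. Then for any $\psi\in\dom H$
$$
\int_{\mathbb R}\av{i[H,K]}_{\e^{-itH}\psi}\,\dd t\le2\|\psi\|\sup_{t\in\mathbb R}\|K\e^{-itH}\psi\|.
$$
\end{Lemma}

\begin{proof}
The operator $K$ is $H$-bounded, so $t\mapsto K\e^{-itH}\psi$ is continuous. Hence the integrand
is the derivative of $\av K_{\e^{-itH}\psi}$.
\end{proof}

We shall also use the Kato-Putnam theorem \cite[Theorem XIII.28]{RS}: if $H$ and $K$ are bounded
and selfadjoint, and if $i[H,K]$ is positive and injective, then $H$ is purely absolutely
continuous.

The idea of proving completeness by means of a commutator which dominates the interaction is due
to Lavine \cite{La}, who applied it to repulsive potentials. One could instead treat the
interaction as a small smooth perturbation, as in \cite{IO}, but the admissible coupling would
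then depend on the number of particles.

\section{Statement of the main result}\label{statement}
\setcounter{equation}{0}

Let $\mathbb F(X)$ be the set of finite subsets of $X$, and let $\HH:=\ell^2[\mathbb F(X)]$. We
write $\HH_{\rm fin}$ for the finitely supported vectors and $\Omega$ for the basis vector of the
empty set. The operator $b_x$ acts by $(b_x\psi)(\alpha)=\psi(\alpha\cup\{x\})$ if
$x\notin\alpha$, and $(b_x\psi)(\alpha)=0$ otherwise. We put $\NN:=\sum_xn_x$,
$b(f):=\sum_x\overline{f(x)}\,b_x$ and $b_I:=\prod_{x\in I}b_x$ for $I\in\mathbb F(X)$.

We identify $\HH$ with the subspace of $\FF$ in which no vertex is occupied twice, and denote by
$J$ the orthogonal projection of $\FF$ onto $\HH$. Then $b_x$ is the restriction to $\HH$ of the
bosonic annihilation operator $c_x$. For a bounded operator $T$ in $\ell^2(X)$ we set
$$
\Lambda(T):=J\,\dd\Gamma(T)|_\HH=\sum_{x,y}T(x,y)\,b_x^*b_y.
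$$
The map $\Lambda$ preserves positivity, $\Lambda(T)$ commutes with $\NN$, and
$\|\Lambda(T)\psi\|\le\|T\|\,\|\NN\psi\|$. The operator $\Lambda(h)$ is the Hamiltonian of the XY
model.

A \emph{monomial} is an operator $b_I^*b_{I'}$. Its \emph{support} is $I\cup I'$ and its
\emph{type} is $(\#I,\#I')$. The monomials form a basis of the local observables. An
\emph{interaction} is a formal sum $F=\sum F(I,I')\,b_I^*b_{I'}$, taken modulo constants, whose
coefficients are invariant under the automorphisms of $X$. It is \emph{selfadjoint} if
$F(I,I')=\overline{F(I',I)}$. We fix a vertex $o$, denote by $\ell(Y)$ the number of vertices of
the smallest subtree containing $Y$, and put
$$
\|F\|_a:=\sum_{I\cup I'\ni o}\e^{a\ell(I\cup I')}\,|F(I,I')|.
$$
By invariance this does not depend on $o$.

\begin{Definition}
An interaction is \emph{dressed} if it only contains monomials of type $(1,1)$ and monomials of
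types $(j,j')$ with $j,j'\ge2$.
\end{Definition}

Such an interaction annihilates $\Omega$ and preserves the one-particle subspace, but it need not
commute with $\NN$. For a selfadjoint dressed interaction $D$ and $m\in\mathbb R$ we consider
\begin{equation}\label{H}
H:=m\NN+\Lambda(h)+D=\Lambda(h_1)+D_2.
\end{equation}
Here $h_1$ is the restriction of $H$ to the one-particle subspace $\ell^2(X)$, and $D_2$ gathers
the monomials of types $(j,j')$ with $j,j'\ge2$. The free Hamiltonian is $H_0:=\dd\Gamma(h_1)$ in
$\FF$. Finally, if $d$ denotes the distance in $X$, close pairs of particles are counted by the
quadratic form
$$
\av Q_\phi:=\sum_{x,y\in X}\e^{-ad(x,y)}\,\|c_xc_y\phi\|^2,\qquad\phi\in\FF.
$$

\begin{Theorem}\label{commutator}
There exist constants $a\ge4$ and $\varepsilon_*,m_*,c>0$, and bounded selfadjoint operators $k$
and $G$ in $\ell^2(X)$ with $G$ positive and injective, all depending only on $q$, such that the
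following holds. If $\|D\|_a\le\varepsilon_*$ and $|m|\ge m_*$, then $H$ is selfadjoint on
$\dom\NN$, has $\HH_{\rm fin}$ as a core, and
\begin{equation}\label{main}
\av{i[H,\Lambda(k)]}_\psi\ge c\,\av{\Lambda(G)}_\psi+c\,\av Q_\psi,\qquad\psi\in\dom\NN.
\end{equation}
\end{Theorem}

\begin{Theorem}\label{complete}
Under the same assumptions the wave operators
$$
W_\pm:=\mathop{\mathrm{s\text{-}lim}}_{t\to\pm\infty}\e^{itH}J\e^{-itH_0}
$$
exist and are unitary from $\FF$ onto $\HH$. One has $H=W_\pm H_0W_\pm^*$, and $H$ is purely
absolutely continuous on $\Omega^\perp$.
\end{Theorem}

\section{Proof of the main result}\label{proofs}
\setcounter{equation}{0}

In this section $C$ and $c$ denote positive constants which depend only on $q$. Unless otherwise
stated, $\psi$ belongs to $\HH_{\rm fin}$.

We orient $X$ towards one of its ends. Each vertex $x$ then has one father $p(x)$ and $q$ sons. A
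\emph{block of rank $r$} is a set $p^{-r}(v)$; it has $q^r$ elements. Two blocks are nested or
disjoint. We write $\beta_r(x)$ for the block of rank $r$ containing $x$, and we call
$\bigcup_r\beta_r(x)$ the \emph{level} of $x$. The norm of the restriction of $f$ to a block
$\beta$ is denoted by $\|f\|_\beta$.

Put $(uf)(x):=f(p(x))$, so that $h=u+u^*$. As in \cite{AF,GG} we use that $s:=q^{-1/2}u$ is an
isometry. The projection $P_r:=s^rs^{*r}$ averages over the blocks of rank $r$, and it tends
strongly to $P_\infty:=0$. Hence the projections $\pi_r:=P_r-P_{r+1}$, $r\ge0$, add up to the
identity. They satisfy $s\pi_r=\pi_{r+1}s$ and $\pi_0s=0$. With $\theta:=3/4$ and $\mu:=2/3$ we
define
\begin{gather*}
w:=\sum_{r\ge0}\theta^{r/2}\pi_r,\qquad g:=\sum_{r\ge0}\mu^r\pi_r,\qquad
G:=w(1-s^2)^*(1-s^2)w,\\
k_0:=i(u^*-u),\qquad k_1:=i(w^2u^*-uw^2).
\end{gather*}

\begin{Lemma}\label{one}
\begin{enumerate}
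\item[(a)] One has $i[h,k_0]=2q\pi_0$ and $i[h,k_1]=\frac q3(8\pi_0-G)$.
\item[(b)] One has $\pi_0\le g\le CG$, $k_1^2\le CG$ and $hGh\le CG$. In particular $G$ is
injective.
\item[(c)] For $z\in X$, $0\le R\le\infty$ and $f\in\ell^2(X)$,
\begin{equation}\label{point}
|f(z)-(P_Rf)(z)|^2\le4\sum_{r<R}\mu^r\|\pi_rf\|^2_{\beta_r(z)}.
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The first identity follows from $[u^*,u]=q\pi_0$. Since $ws=\theta^{1/2}sw$ and
$sw^2s^*=\theta^{-1}(w^2-\pi_0)$, one has
$$
[s^*,sw^2]=\theta^{-1}\pi_0-(\theta^{-1}-1)w^2,\qquad[s,sw^2]=(\theta^{-1}-1)\,ws^2w.
$$
The operator $i[h,k_1]$ is the sum of $q[s+s^*,sw^2]$ and its adjoint, and
$G=w(2-s^2-s^{*2})w$. This gives the second identity.

(b) For any $\varphi$ one has $\pi_r\varphi=\pi_r(1-s^2)\varphi+s^2\pi_{r-2}\varphi$, with
$\pi_{-1}=\pi_{-2}=0$. By induction $\|\pi_r\varphi\|^2\le(r+1)\|(1-s^2)\varphi\|^2$. Taking
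$\varphi=wf$ we get $\theta^r\pi_r\le(r+1)G$, and $g\le CG$ follows because $\mu<\theta$. Next,
$\|k_1f\|\le C\|w^2f\|$, and $w^4\le g$ because $\theta^2<\mu$. The bound on $hGh$ follows from
$$
(1-s^2)ws=\theta^{1/2}s(1-s^2)w,\qquad(1-s^2)ws^*=\theta^{-1/2}(s^*+s\pi_0)(1-s^2)w.
$$

(c) The function $\pi_rf$ is constant on $\beta_r(z)$, so
$|(\pi_rf)(z)|^2=q^{-r}\|\pi_rf\|^2_{\beta_r(z)}$. Now sum over $r<R$, using the Cauchy-Schwarz
inequality and $\sum_r(q\mu)^{-r}\le4$.
\end{proof}

For $Z\in\mathbb F(X)$ let $f_Z(x):=(b_x\psi)(Z)$. This is the wave function of one particle when
the others occupy $Z$, and it vanishes on $Z$. For bounded $T$ one has
\begin{equation}\label{freeze}
\av{\Lambda(T)}=\sum_Z\av{f_Z,Tf_Z},\qquad\sum_y\|b(T\delta_y)\psi\|^2=\av{\Lambda(TT^*)}.
\end{equation}

Let $T$ and $T'$ be bounded and selfadjoint. From $[b_y,b_x^*]=\delta_{xy}(1-2n_y)$ we get
\begin{equation}\label{bK}
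[b_y,\Lambda(T')]=(1-2n_y)\,b(T'\delta_y).
\end{equation}
Therefore $[\Lambda(T),\Lambda(T')]$ is the difference between
$\sum_yb(T\delta_y)^*(1-2n_y)b(T'\delta_y)$ and its adjoint. In other words,
\begin{equation}\label{hardcore}
\av{i[\Lambda(T),\Lambda(T')]}=\av{\Lambda(i[T,T'])}
+4\im\sum_y\av{b_yb(T\delta_y)\psi,\,b_yb(T'\delta_y)\psi}.
\end{equation}

The next lemma contains the algebraic fact on which the paper rests.

\begin{Lemma}\label{XY}
\begin{enumerate}
\item[(a)] The operator $B:=i[\Lambda(h),\Lambda(k_0)]$ satisfies
$$
B\ge c\,\Lambda(\pi_0)+c\sum_{x\sim y}n_xn_y.
$$
\item[(b)] There exists $\epsilon\in(0,1)$ such that $k:=k_0-\epsilon k_1$ satisfies
$i[\Lambda(h),\Lambda(k)]\ge c\,\Lambda(G)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) For $v\in X$ put
$$
S_v:=\sum_{p(y)=v}b_y,\qquad\nu_v:=\sum_{p(y)=v}n_y,\qquad E_v:=q\nu_v-S_v^*S_v.
$$
The operator $E_v$ is the sum of $(b_y-b_{y'})^*(b_y-b_{y'})$ over the unordered pairs of sons of
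$v$, so it is positive. Moreover $\sum_vE_v=q\Lambda(\pi_0)$ and
$\sum_vn_v\nu_v=\sum_{x\sim y}n_xn_y$. Since $b(h\delta_y)=S_y+b_{p(y)}$ and
$b(k_0\delta_y)=i(S_y-b_{p(y)})$, Formula \eqref{hardcore} gives $B=2\sum_vF_v$ with
\begin{equation}\label{Fv}
F_v:=E_v+2n_v(S_v^*S_v-\nu_v)=(1-n_v)E_v+n_v\big(S_v^*S_v+(q-2)\nu_v\big)\ge0.
\end{equation}
As $E_v\le F_v+2n_v\nu_v$, it remains to bound $\sum_vn_v\nu_v$ by $CB$. For $q\ge3$ this is clear
from \eqref{Fv}.

Let $q=2$, and put $A_v:=b_y-b_{y'}$, where $y,y'$ are the sons of $v$. Then $E_v=A_v^*A_v$ and
$2\nu_v=S_v^*S_v+A_v^*A_v$, so only $\|b_vA_v\psi\|$ has to be estimated. Let $z$ be the father of
$v$, let $v'$ be its other son, and put $L:=(1-n_z)(b_v-b_{v'})+n_zS_z$. Then $L^*L=F_z$ and
$b_v=L+(1-2n_z)b_{v'}$. Multiplying on the left by $(1-n_v)A_v$ we obtain
$$
b_vA_v=(1-n_v)A_vL+(1-2n_z)b_{v'}(1-n_v)A_v.
$$
Thus $\|b_vA_v\psi\|\le2\av{F_z}^{1/2}+\av{F_v}^{1/2}$. Squaring and summing over $v$ gives the
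claim.

(b) By (a) one has $\sum_y\|b_yb(h\delta_y)\psi\|^2\le C\av B$. By \eqref{freeze} and Lemma
\ref{one}.(b) one has $\sum_y\|b(k_1\delta_y)\psi\|^2\le C\av{\Lambda(G)}$. Hence
\eqref{hardcore} and Lemma \ref{one}.(a) give
$$
\av{i[\Lambda(h),\Lambda(k)]}\ge(1-C\epsilon)\av B+\tfrac{q\epsilon}3\av{\Lambda(G)}
-C\epsilon\av B^{1/2}\av{\Lambda(G)}^{1/2}.
$$
For small $\epsilon$ the right-hand side is at least $\frac{q\epsilon}6\av{\Lambda(G)}$.
\end{proof}

From now on $k$ is fixed, and $K:=\Lambda(k)$. We have to show that $\Lambda(G)$ controls the
number of pairs at any given distance. For bosons such a bound cannot be uniform in the number of
particles, so the vanishing of $f_Z$ on $Z$ must be used. We do this in the spirit of Dyson's
lower bound for the energy of a hard-sphere gas \cite{Dy}.

Given $\alpha\in\mathbb F(X)$, call a block \emph{crowded} if it contains at least three points of
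$\alpha$. For $x\in\alpha$ let $\beta(x,\alpha)$ be the smallest crowded block containing $x$, and
put
$$
\varrho(\alpha):=\sum_{x\in\alpha}\frac1{\#\beta(x,\alpha)}\,.
$$
A term is zero by convention if there is no such block. We regard $\varrho$ as a multiplication
operator in $\HH$.

\begin{Lemma}\label{density}
One has $\varrho\le C\Lambda(g)$.
\end{Lemma}

\begin{proof}
By the \emph{parts} of a block of rank $R\ge1$ we mean its $q$ sub-blocks of rank $R-1$.

(i) If $\beta=\beta(x,\alpha)$, then $x$ lies in a part of $\beta$ which is not crowded. So a
given block arises from at most $2q$ points $x$. Every crowded block contains a minimal crowded
block $\beta'$, and the blocks containing $\beta'$ have cardinalities $q^j\#\beta'$, $j\ge0$.
Hence $\varrho(\alpha)\le4q\sum_{\beta'}1/\#\beta'$, where $\beta'$ runs over the minimal crowded
blocks.

(ii) For $Z\in\mathbb F(X)$ let $\mathcal B(Z)$ be the family of blocks which contain fewer than
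$2q$ points of $Z$ and have at least two parts meeting $Z$. Along a chain of such blocks the
number of points of $Z$ increases strictly. So each vertex lies in at most $2q$ blocks of
$\mathcal B(Z)$.

A minimal crowded block $\beta'$ has at most two points of $\alpha$ in each part. It belongs to
$\mathcal B(\alpha\setminus\{x\})$ for some $x\in\alpha\cap\beta'$: take $x$ in a part with two
points if there is one, and any $x$ otherwise. Together with (i) this gives
$$
\av\varrho\le4q\sum_Z\sum_{\beta\in\mathcal B(Z)}\frac{\|f_Z\|_\beta^2}{\#\beta}\,.
$$

(iii) Fix $Z$ and write $f=f_Z$. For $\beta\in\mathcal B(Z)$ of rank $R$ choose $z\in Z\cap\beta$.
Since $f(z)=0$, the inequality \eqref{point} gives
$$
\frac{\|f\|_\beta^2}{\#\beta}=|(P_Rf)(z)|^2+q^{-R}\sum_{r<R}\|\pi_rf\|_\beta^2
\le\sum_{r<R}\Big(4\mu^r\|\pi_rf\|^2_{\beta_r(z)}+q^{-R}\|\pi_rf\|_\beta^2\Big).
$$
We sum over $\beta$. By (ii) each block occurs at most $2q$ times as $\beta_r(z)$. In the last term
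we use that blocks of equal rank are disjoint and that $\sum_{R>r}q^{-R}\le\mu^r$. The sum is thus
at most $(8q+1)\av{f,gf}$, and \eqref{freeze} concludes the proof.
\end{proof}

\begin{Lemma}\label{pairs}
Put $e(x,y):=\|b_xb_y\psi\|^2+\|b_xb(k\delta_y)\psi\|^2$. Then for any $l\ge0$
$$
\sum_{d(x,y)\le l}e(x,y)\le C^{l+1}\av{\Lambda(G)}.
$$
\end{Lemma}

\begin{proof}
(i) Let $Y\in\mathbb F(X)$. For $z\in Y$ let $R(z)\le\infty$ be the supremum of the ranks $r$ such
that $\beta_r(z)$ contains at most two points of $Y$. Let $\mathcal G(Y)$ be the family of the
blocks $\beta_{R(z)}(z)$ with $R(z)<\infty$. These blocks are disjoint. Since
$\beta_{R(z)+1}(z)=\beta(z,Y)$, one has $\sum_{\gamma\in\mathcal G(Y)}1/\#\gamma\le q\varrho(Y)$.
We apply \eqref{point} at each $z\in Y$ with $R=R(z)$. Each block which occurs contains at most two
points of $Y$, so
\begin{equation}\label{trace}
\sum_{z\in Y}|f(z)|^2\le16\av{f,gf}+4\sum_{\gamma\in\mathcal G(Y)}\frac{\|f\|_\gamma^2}{\#\gamma}\,.
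\end{equation}

(ii) We first count the pairs in which one particle is an ancestor of the other. For $j\ge1$,
$$
\sum_y\|b_{p^j(y)}b_y\psi\|^2\le q^j\sum_Z\sum_{z\in p^j(Z)}|f_Z(z)|^2.
$$
We use \eqref{trace} with $Y=p^j(Z)$ and $f=f_Z$. If $\alpha=Z\cup\{x\}$, then $p^j(Z)$ and
$p^j(\alpha)$ coincide on the level of $x$. So the last term of \eqref{trace}, summed over $Z$,
equals
$$
4\sum_\alpha|\psi(\alpha)|^2\sum_{\gamma\in\mathcal G(p^j(\alpha))}\frac{\#(\alpha\cap\gamma)}{\#\gamma}\,.
$$
If $\gamma$ contains at least three points of $\alpha$, it contains $\beta(x,\alpha)$ for each
$x\in\alpha\cap\gamma$. Such blocks thus contribute at most $\varrho(\alpha)$ to the inner sum. By
(i) the other blocks contribute at most $2q\varrho(p^j(\alpha))$.

Now $\varrho(p^j(\alpha))\le q^j\varrho(\alpha)$. Indeed, if $z=p^j(y)$ with $y\in\alpha$, then the
inverse image of $\beta(z,p^j(\alpha))$ under $p^j$ is a block which contains $y$ and is crowded
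for $\alpha$. With Lemma \ref{density} we conclude that
\begin{equation}\label{ancestor}
\sum_y\|b_{p^j(y)}b_y\psi\|^2\le Cq^{2j}\av{\Lambda(g)}.
\end{equation}
This is also true for $j=0$, because $b_y^2=0$.

(iii) Let $d(x,y)\le l$. After exchanging $x$ and $y$ if necessary, there is $j\le l$ such that
$x':=p^j(y)$ belongs to $\beta_l(x)$. Then $P_l\delta_x=P_l\delta_{x'}$, and therefore
$$
\|b_xb_y\psi\|\le\|b_{x'}b_y\psi\|+\|b((1-P_l)\delta_x)\psi\|+\|b((1-P_l)\delta_{x'})\psi\|.
$$
We square and sum over the pairs $(x,y)$. Each term on the right is repeated at most $C^{l+1}$
times. By \eqref{ancestor}, \eqref{freeze} and the inequality $1-P_l\le\mu^{-l}g$, the sum is at
most $C^{l+1}\av{\Lambda(g)}$. Finally
$$
\|b_xb(k\delta_y)\psi\|\le\sum_{z\sim y}\|b_xb_z\psi\|+\|b(k_1\delta_y)\psi\|,
$$
and the lemma follows from the preceding bound, \eqref{freeze} and Lemma \ref{one}.(b).
\end{proof}

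\begin{proof}[Proof of Theorem \ref{commutator}]
(i) Let $F$ be a dressed interaction, and let $F^{(j)}$ be its part which changes $\NN$ by $j$. In
each monomial $I$ and $I'$ are non-empty, and $\|b_I\psi\|\le\|b_x\psi\|$ for $x\in I$. So the
Cauchy-Schwarz inequality gives
\begin{equation}\label{form}
|\av{\psi',F^{(j)}\psi}|\le\e^{-|j|}\|F\|_1\|\NN^{1/2}\psi'\|\,\|\NN^{1/2}\psi\|.
\end{equation}
Applying this in each eigenspace of $\NN$ we get
$\|F^{(j)}\psi\|\le\e^{-|j|}(1+|j|)^{1/2}\|F\|_1\|\NN\psi\|$, whence
$\|F\psi\|\le C\|F\|_1\|\NN\psi\|$.

We take $\varepsilon_*\le1$, and $m_*$ so large that
$\|(\Lambda(h)+D)\psi\|\le\frac12|m|\,\|\NN\psi\|$. The Kato-Rellich theorem gives the statements
on the domain of $H$. Moreover
\begin{equation}\label{number}
\|\NN\e^{-itH}\psi\|\le3\|\NN\psi\|,\qquad\psi\in\dom\NN.
\end{equation}
By continuity in the graph norm of $\NN$, and by Fatou's lemma for the term $\av Q$, it is enough
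to prove \eqref{main} on $\HH_{\rm fin}$.

(ii) By invariance, the part of $D$ of type $(1,1)$ is $\sum_{l\ge0}t_l\Lambda(\Sigma_l)$. Here
$\Sigma_l$ has kernel $1$ if $d(x,y)=l$ and $0$ otherwise, and $t_l$ is real with
$|t_l|\le\e^{-a(l+1)}\|D\|_a$. One has $\Sigma_1=h$, $\Sigma_2=h^2-q-1$ and
$\Sigma_{l+1}=h\Sigma_l-q\Sigma_{l-1}$ for $l\ge2$. Thus $\Sigma_l$ is a polynomial of degree $l$
in $h$ whose coefficients are bounded by $C^l$.

By Lemma \ref{one}, $h$ is bounded for the norm $\|G^{1/2}f\|$, and so is the sesquilinear form of
$[h,k]$. The Leibniz rule then gives $\pm i[\Sigma_l,k]\le C^{l+1}G$. Together with
\eqref{hardcore} and Lemma \ref{pairs} this yields
$$
|\av{i[\Lambda(\Sigma_l),K]}|\le C^{l+1}\av{\Lambda(G)}.
$$

(iii) Let $b_I^*b_{I'}$ be a monomial of $D_2$, with support $Y$. By \eqref{bK},
$$
[b_I,K]=\sum_{y\in I}b_{I\setminus\{y\}}(1-2n_y)\,b(k\delta_y),
$$
and each set $I\setminus\{y\}$ is non-empty. The same holds for $I'$. Therefore
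$$
|\av{[b_I^*b_{I'},K]}|\le\|b_I\psi\|\,\|[b_{I'},K]\psi\|+\|[b_I,K]\psi\|\,\|b_{I'}\psi\|
\le2\,\#Y\sum_{x,y\in Y}e(x,y).
$$
If $x,y\in Y$, then $\ell(Y)>d(x,y)$. Since $\#Y\le\e^{\ell(Y)}$, we obtain
$$
|\av{i[D_2,K]}|\le2\|D\|_a\sum_{x,y}\e^{-(a-1)d(x,y)}e(x,y).
$$

(iv) The constants in (ii) and in Lemma \ref{pairs} do not depend on $a$. So we can fix $a\ge4$ such
that $\sum_x\e^{-ad(x,o)}<\infty$ and
$$
|\av{i[D,K]}|\le C\|D\|_a\av{\Lambda(G)},\qquad\av Q\le C\av{\Lambda(G)}.
$$
As $\NN$ commutes with $K$, the estimate \eqref{main} now follows from Lemma \ref{XY}.(b) if
$\varepsilon_*$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
(i) Lemma \ref{smooth}, \eqref{main} and \eqref{number} give
\begin{equation}\label{smoothH}
\int_{\mathbb R}\av Q_{\e^{-itH}\psi}\,\dd t\le C\|\NN\psi\|^2,\qquad\psi\in\dom\NN.
\end{equation}
Restricted to one particle, \eqref{main} reads $i[h_1,k]\ge cG$. So $h_1$ is purely absolutely
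continuous by the Kato-Putnam theorem. The same is then true for $H_0$ on $\Omega_0^\perp$.

Let $\FF_N$ be the $N$-particle subspace of $\FF$. There $Q$ is the multiplication by
$\sum_{j\ne j'}\e^{-ad(x_j,x_{j'})}$. By \eqref{point} with $R=\infty$ one has
$|f(z)|^2\le C\av{f,Gf}$ for all $z$, and hence $Q\le CN\,\dd\Gamma(G)$ on $\FF_N$. Lemma
\ref{smooth} applied to $H_0$ and $\dd\Gamma(k)$ gives
\begin{equation}\label{smooth0}
\int_{\mathbb R}\av Q_{\e^{-itH_0}\phi}\,\dd t\le CN^2\|\phi\|^2,\qquad\phi\in\FF_N.
\end{equation}

(ii) One has $HJ-JH_0=D_2J-JH_0(1-J)$. We claim that for $\psi\in\dom\NN$ and $\phi\in\FF_N$
\begin{equation}\label{factor}
|\av{\psi,(HJ-JH_0)\phi}|\le C\av Q_\psi^{1/2}\av Q_\phi^{1/2}.
\end{equation}
For $D_2J$, choose in each monomial two points of $I$ and two points of $I'$, and apply the
Cauchy-Schwarz inequality. Here one uses that $\|c_xc_yJ\phi\|\le\|c_xc_y\phi\|$, because $J$ is a
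function of the occupation numbers. The other term is
$\sum_{x,y}h_1(x,y)\av{b_x\psi,Jc_y(1-J)\phi}$. In $Jc_y(1-J)\phi$ only those configurations of
$\phi$ survive in which $y$ is occupied twice. So each scalar product is bounded by
$\|b_yb_x\psi\|\,\|c_y^2\phi\|$, which vanishes for $x=y$. For $x\ne y$ one has
$|h_1(x,y)|\le C\e^{-ad(x,y)}$, and \eqref{factor} follows.

(iii) Put $W(t):=\e^{itH}J\e^{-itH_0}$. By \eqref{factor}, for $t<t'$,
\begin{equation}\label{cauchy}
|\av{\psi,(W(t')-W(t))\phi}|^2\le C\int_t^{t'}\av Q_{\e^{-i\tau H}\psi}\,\dd\tau
\int_t^{t'}\av Q_{\e^{-i\tau H_0}\phi}\,\dd\tau.
\end{equation}
Fix $\phi\in\FF_N$ and take $\psi=(W(t')-W(t))\phi$. Then $\|\NN\psi\|\le6N\|\phi\|$ by
\eqref{number}, so the first integral is bounded by \eqref{smoothH}. The second one tends to zero
as $t,t'\to\pm\infty$ by \eqref{smooth0}. Hence the strong limits $W_\pm$ exist. Since $1-J\le Q$,
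the function $t\mapsto\|(1-J)\e^{-itH_0}\phi\|^2$ is integrable. Thus $\|W_\pm\phi\|=\|\phi\|$. The
same argument applies to finite sums of such vectors, so $W_\pm$ is an isometry.

(iv) Now fix $\psi\in\dom\NN$, and take in \eqref{cauchy} the supremum over the unit vectors
$\phi\in\FF_N$. By \eqref{smoothH} and \eqref{smooth0}, the component of $W(t)^*\psi$ in $\FF_N$
converges in norm. By \eqref{number}, the part of $W(t)^*\psi$ with more than $N$ particles has
norm at most $3\|\NN\psi\|/N$ for all $t$. Hence $W(t)^*$ converges strongly to $W_\pm^*$. Each
$W(t)^*$ is an isometry, so $W_\pm^*$ is an isometry too, and $W_\pm$ is unitary. The relation
$\e^{itH}W_\pm=W_\pm\e^{itH_0}$ is immediate from the definition, and $W_\pm\Omega_0=\Omega$. The
last statement thus follows from (i).
\end{proof}

\section{Weakly coupled spins}\label{weak}
\setcounter{equation}{0}

The interaction in \eqref{model} is not dressed in general. In this section we remove the unwanted
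monomials by an automorphism of the algebra $\Alg$ of quasi-local observables. This is a version
of the clothing transformation of \cite{GrS}. We construct it by an iteration of the kind used in
\cite{DFFR,BHM}.

Let $F$ be a selfadjoint interaction with $\|F\|_1<\infty$. By \cite[Theorem 6.2.4]{BR}, the
closure of the derivation $O\mapsto i[F,O]$, defined on local observables, generates a strongly
continuous group $\tau^F_t$ of automorphisms of $\Alg$. A \emph{ground state} of $F$ is a state
$\omega$ such that $\omega(O^*[F,O])\ge0$ for all $O$ in the domain of the generator.

We denote by $\Alg_\zeta$ the Banach space of the observables $O=\sum O(I,I')b_I^*b_{I'}$ for which
$$
\|O\|_\zeta:=\sum_{I,I'}\e^{\zeta\ell(I\cup I'\cup\{o\})}|O(I,I')|<\infty.
$$
These are the exponentially localised observables of Theorem \ref{first}. We write $\PP F$ for the
part of an interaction $F$ made of the types $(j,j')$ with $j\ne j'$ and $\min(j,j')\le1$. Thus
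$F$ is dressed if and only if $\PP F=0$. Commutators of interactions are computed monomial by
monomial, and $\ad_F:=[F,\cdot\,]$.

\begin{Lemma}\label{Lie}
\begin{enumerate}
\item[(a)] Let $F$ be an interaction, and let $F'$ be an interaction or an element of
$\Alg_\zeta$. If $0<\delta\le\zeta-1$, then
$$
\|\ad_F^nF'\|_{\zeta-\delta}\le n!\,\big(6\|F\|_\zeta/\delta\big)^n\,\|F'\|_\zeta.
$$
\item[(b)] If $\zeta\ge1$, $\PP D=0$ and $\PP E=E$, then
$\|\PP[D,E]\|_\zeta\le14\,\|D\|_\zeta\,\|[\NN,E]\|_\zeta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Consider two monomials whose supports $Y$ and $Y'$ have $j$ common points. They commute if
$j=0$. Otherwise, since $b_xb_x^*=1-n_x$, their product in either order is a signed sum of at most
$2^j$ monomials supported in $Y\cup Y'$. Also $\ell(Y\cup Y')\le\ell(Y)+\ell(Y')-j$. So for
$\zeta\ge1$ the total weight of their commutator is at most $2\e^{\zeta\ell(Y)}\e^{\zeta\ell(Y')}$.

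A resulting support contains $o$ only if $Y$ or $Y'$ does. We fix the monomial containing $o$ and
sum over the other one, which has to meet it. This gives
\begin{equation}\label{bracket}
\|[F,F']\|_\zeta\le2\|F\|'_\zeta\|F'\|_\zeta+2\|F\|_\zeta\|F'\|'_\zeta,
\end{equation}
where $\|\cdot\|'_\zeta$ is defined with an additional factor $\#(I\cup I')$. If $F'$ is an
observable, the same count gives the last term alone. As
$\|F\|'_{\zeta-\delta}\le(\e\delta)^{-1}\|F\|_\zeta$, we get
$\|[F,F']\|_{\zeta-\delta}\le2\delta^{-1}\|F\|_\zeta\|F'\|_\zeta$. We apply this $n$ times with
$\delta/n$ in place of $\delta$, and use $n^n\le\e^nn!$.

(b) The map $\ad_\NN$ multiplies a monomial of type $(j,j')$ by $j-j'$. In $E$ one has
$1\le|j-j'|$ and $j+j'\le3|j-j'|$. Hence $\|E\|_\zeta\le\|[\NN,E]\|_\zeta$ and
$\|E\|'_\zeta\le3\|[\NN,E]\|_\zeta$.

In each monomial $b_I^*b_{I'}$ of $D$ we mark at most four vertices: the whole support if the type
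is $(1,1)$, and otherwise two points of $I$ and two points of $I'$. Suppose that a monomial of $E$
avoids the marked vertices. Then the commutator is zero in the first case. In the second case all
its monomials keep the marked factors, so they are annihilated by $\PP$. Therefore, when we
estimate $\PP[D,E]$ as in \eqref{bracket}, we can replace $\|D\|'_\zeta$ by $4\|D\|_\zeta$. This
gives the result.
\end{proof}

\begin{Proposition}\label{dressing}
Let $\mathcal V$ be a selfadjoint interaction with $\|\mathcal V\|_{a+1}<\infty$, and let
$H_\lambda=\NN+\lambda\mathcal V$. For small $\lambda$ there exist a selfadjoint dressed
interaction $\widetilde H$ and an automorphism $\eta$ of $\Alg$ such that
$$
\|\widetilde H-\NN-\lambda(1-\PP)\mathcal V\|_a=O(\lambda^2),\qquad
\eta\circ\tau_t^{H_\lambda}=\tau_t^{\widetilde H}\circ\eta.
$$
Both $\eta$ and $\eta^{-1}$ map the local observables into $\Alg_2$.
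\end{Proposition}

\begin{proof}
(i) Put $a_n:=a+2^{-n}$ and $\delta_n:=a_n-a_{n+1}$. We construct selfadjoint interactions
$H^{(n)}=\NN+D^{(n)}+R^{(n)}$ with $\PP D^{(n)}=0$ and $\PP R^{(n)}=R^{(n)}$, starting from
$H^{(0)}=H_\lambda$. Let $\varepsilon_n:=\|R^{(n)}\|_{a_n}$, and suppose that
$\|D^{(n)}\|_{a_n}\le1/28$. By Lemma \ref{Lie}.(b) and a Neumann series, the equation
$$
[\NN,E_n]+\PP[D^{(n)},E_n]=R^{(n)},\qquad\PP E_n=E_n,
$$
has a unique solution with $\|[\NN,E_n]\|_{a_n}<\infty$, and $\|E_n\|_{a_n}\le2\varepsilon_n$. By
uniqueness $E_n^*=-E_n$. We set $H^{(n+1)}:=\exp(\ad_{E_n})H^{(n)}$, that is,
$$
H^{(n+1)}=\NN+D^{(n)}-(1-\PP)[D^{(n)},E_n]+[E_n,R^{(n)}]
+\sum_{j\ge2}\frac1{j!}\ad_{E_n}^{j-1}[E_n,H^{(n)}].
$$
As long as $\varepsilon_n/\delta_n$ is small, Lemma \ref{Lie}.(a) gives
$$
\varepsilon_{n+1}\le C\delta_n^{-2}\varepsilon_n^2,\qquad
\|D^{(n+1)}-D^{(n)}\|_{a_{n+1}}\le C\delta_n^{-1}\varepsilon_n\|D^{(n)}\|_{a_n}
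+C\delta_n^{-2}\varepsilon_n^2.
$$
Both $\varepsilon_0$ and $\|D^{(0)}\|_{a_0}$ are $O(\lambda)$. So for small $\lambda$ one gets by
induction $\varepsilon_n\le8^{-n}\varepsilon_0$ and $\|D^{(n)}-D^{(0)}\|_{a_n}=O(\lambda^2)$,
uniformly in $n$. In particular the iteration can be continued indefinitely, and $H^{(n)}$
converges in the norm $\|\cdot\|_a$ to an interaction $\widetilde H$ as in the statement.

(ii) Let $\eta_n:=\tau_1^{-iE_n}$. On $\Alg_\zeta$ with $1+\delta_n\le\zeta\le a$, Lemma
\ref{Lie}.(a) shows that $\eta_n^{\pm1}$ is given by the series $\exp(\pm\ad_{E_n})$, and that
$$
\|\eta_n^{\pm1}(O)-O\|_{\zeta-\delta_n}\le C\delta_n^{-1}\varepsilon_n\|O\|_\zeta.
$$
One has $\sum_n\delta_n=1$ and $\sum_n\delta_n^{-1}\varepsilon_n<\infty$. So the products
$\eta^{(n)}:=\eta_{n-1}\cdots\eta_0$ and their inverses are uniformly bounded from $\Alg_\zeta$ to
$\Alg_{\zeta-1}$ for $2\le\zeta\le a$. It follows that $\eta^{(n)}(O)$ and $(\eta^{(n)})^{-1}(O)$
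converge in $\Alg_{a-2}\subset\Alg_2$ for local $O$. The limits define an automorphism $\eta$ and
its inverse.

The Jacobi identity, applied to the absolutely convergent series, gives
$\eta^{(n)}([H_\lambda,O])=[H^{(n)},\eta^{(n)}(O)]$ for local $O$. In the limit
$\eta([H_\lambda,O])=[\widetilde H,\eta(O)]$. The local observables form a core for the generator
of $\tau^{H_\lambda}$, and $\Alg_2$ lies in the domain of the generator of $\tau^{\widetilde H}$.
Hence $\eta$ intertwines the two groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{first}]
Let $\mathcal V:=\sum_{x\sim y}V_{xy}$. A monomial supported on an edge has type $(j,j')$ with
$j,j'\le2$, so
$$
(1-\PP)\mathcal V=m'\NN+\kappa\Lambda(h)+\Delta\sum_{x\sim y}n_xn_y
$$
for some real $m'$. We choose $\Delta_0>0$ with
$\Delta_0\|\sum_{x\sim y}n_xn_y\|_a\le\varepsilon_*/2$. By Proposition \ref{dressing}, for small
$\lambda\ne0$ one has $\widetilde H=\lambda\kappa H$, where $H$ is of the form \eqref{H} with
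$m=(1+\lambda m')/(\lambda\kappa)$, $|m|\ge m_*$ and $\|D\|_a\le\varepsilon_*$.

Put $F:=\widetilde H-\NN$, so that $\|F\|_a=O(\lambda)$. By \eqref{form} the operator
$\widetilde H$ in $\HH$ is positive, and $\widetilde H\Omega=0$. Hence
$\omega_0:=\av{\Omega,\cdot\,\Omega}$ is a ground state of $\widetilde H$. Let $\omega$ be any
ground state, and put $\nu:=\sup_x\omega(n_x)$. For each monomial $M=b_I^*b_{I'}$ of $F$ the set
$I'$ is non-empty, so the Cauchy-Schwarz inequality gives $|\omega(b_x^*[M,b_x])|\le2\nu$. Thus
$$
0\le\omega(b_x^*[\widetilde H,b_x])\le-\omega(n_x)+2\nu\|F\|_a.
$$
For small $\lambda$ this forces $\nu=0$, that is $\omega=\omega_0$.

It follows that $\omega_0\circ\eta$ is the unique ground state of $H_\lambda$. Its representation
is $O\mapsto\eta(O)$ in $\HH_\lambda=\HH$, with cyclic vector $\Omega$. The generator $\mathsf H$
coincides with $\widetilde H$ on the core $\HH_{\rm fin}$, so $\mathsf H=\widetilde H$. This proves
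(a).

We set $\tilde b_x:=\eta^{-1}(b_x)$, which is represented by $b_x$, and
$h_\lambda:=\lambda\kappa h_1$. The operator $h_1$ is a norm convergent series in the $\Sigma_l$,
hence a continuous function of $h$. Since $\widetilde H$ is dressed, (b) holds. Finally
$$
Jc^*(f_1)\cdots c^*(f_N)\Omega_0=b(f_1)^*\cdots b(f_N)^*\Omega.
$$
So (c) and the last assertion follow from Theorem \ref{complete}, the signs $\pm$ being exchanged
if $\lambda\kappa<0$.
\end{proof}

\section{Examples}\label{examples}
\setcounter{equation}{0}

For the Ising coupling $V=\sigma_1\otimes\sigma_1$ one has $\kappa=1$ and $\Delta=0$. Thus the
Ising model in a strong transverse field is asymptotically complete on every homogeneous tree of
degree at least three. One may add to $V$ any multiple of $\sigma_1\otimes1+1\otimes\sigma_1$,
which represents a longitudinal field, since this changes neither $\kappa$ nor $\Delta$.

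For the XYZ coupling $V=\sum_{j=1}^3J_j\,\sigma_j\otimes\sigma_j$ one has $\kappa=J_1+J_2$ and
$\Delta=4J_3$. Theorem \ref{first} applies if $4|J_3|<\Delta_0|J_1+J_2|$. The difference $J_1-J_2$,
which governs the creation of pairs, is not restricted.

The range of the coupling plays no role in the proof. The conclusions of Theorem \ref{first} hold
for $\NN+\lambda\mathcal V$ whenever $\mathcal V$ is a selfadjoint interaction of finite range with
$(1-\PP)\mathcal V=m'\NN+\kappa(\Lambda(h)+\mathcal V')$, $\kappa\ne0$ and
$\|\mathcal V'\|_a\le\varepsilon_*/2$.

In all these cases the spectrum of $h_\lambda$ is an interval $[e_-,e_+]$ with $0<e_-<e_+$, and
$$
\sigma(\mathsf H)=\{0\}\cup\bigcup_{N\ge1}[Ne_-,Ne_+].
$$
For large $N$ these bands overlap, so conservation of energy does not forbid the production of
particles. The unitarity of the scattering operator $W_+^*W_-$ includes this regime. We have not
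computed its matrix elements.

\section{The XY model on a tree}\label{xysection}
\setcounter{equation}{0}

Let $\mathbb F_N(X)$ be the graph considered in \cite[Section 8]{MRT}. Its vertices are the subsets
of $X$ with $N$ elements, and two subsets are adjacent if one is obtained from the other by moving
a point along an edge of $X$. Its adjacency operator is the restriction of $\Lambda(h)$ to the
$N$-particle subspace. More generally, up to a constant and a multiple of $\NN$, the XXZ
Hamiltonian
$$
\frac12\sum_{x\sim y}\Big(\sigma_1^{(x)}\sigma_1^{(y)}+\sigma_2^{(x)}\sigma_2^{(y)}
+\frac\Delta2\,\sigma_3^{(x)}\sigma_3^{(y)}\Big)
$$
is equal to $\Lambda(h)+\Delta\sum_{x\sim y}n_xn_y$. We denote by $M_N$ the restriction of the
latter operator to $\ell^2[\mathbb F_N(X)]$.

\begin{Corollary}\label{XXZ}
Let $|\Delta|\le\Delta_0$. For every $N\ge1$ the wave operators
$\mathop{\mathrm{s\text{-}lim}}_{t\to\pm\infty}\e^{itM_N}J\e^{-it\,\dd\Gamma(h)}$ are unitary from
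$\FF_N$ onto $\ell^2[\mathbb F_N(X)]$. In particular $M_N$ is purely absolutely continuous, with
spectrum $[-2N\sqrt q,2N\sqrt q]$.
\end{Corollary}

\begin{proof}
Apply Theorem \ref{complete} with $D=\Delta\sum_{x\sim y}n_xn_y$ and $m=m_*$. Since $D$ commutes
with $\NN$, the term $m\NN$ cancels in the wave operators. It remains to recall that
$\sigma(h)=[-2\sqrt q,2\sqrt q]$.
\end{proof}

\begin{Remark}
Some bound on $\Delta$ is necessary. A pair of adjacent particles has mean energy $\Delta$, so for
$|\Delta|>4\sqrt q$ the spectrum of $M_2$ is not contained in that of two free particles. The
constant $\Delta_0$ given by our proof is small, and it does not reach the value $\Delta=2$ of the
isotropic Heisenberg model.
\end{Remark}

\begin{Remark}
The branching of the tree is used twice, in the positivity of \eqref{Fv} and in the convergence of
$\sum_r(q\mu)^{-r}$. For $q=1$ the expression \eqref{Fv} vanishes identically, which is the
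commutation relation used in \cite{MRT}. On $\mathbb Z^d$ with $d\ge2$ we have no substitute for
Lemma \ref{XY}, and the corresponding problem is left open here.
\end{Remark}

\end{document}
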